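\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\pD}{{}^pD}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Algebraic approximation and the decomposition theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the decomposition theorem and the relative hard Lefschetz theorem from algebraic varieties to excellent schemes of equal characteristic. Let $Y$ be a finite-dimensional excellent scheme with a dimension function, defined over a field in which $\ell$ is invertible. For every proper morphism $f\colon X\to Y$, the direct image of the $\ell$-adic intersection complex of $X$ is a direct sum of shifted intersection complexes. As a consequence, we obtain the decomposition theorem for projective morphisms of rigid analytic spaces of characteristic zero, conjectured by Bhatt and Hansen. We also show that the $p$-adic intersection cohomology of a proper rigid space over a $p$-adic field is de Rham.

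\vskip 0.5\baselineskip

\noindent{\sc R\'esum\'e.} Nous \'etendons le th\'eor\`eme de d\'ecomposition et le th\'eor\`eme de Lefschetz difficile relatif aux sch\'emas excellents d'\'egale caract\'eristique, de dimension finie et munis d'une fonction de dimension. Il en r\'esulte le th\'eor\`eme de d\'ecomposition pour les morphismes projectifs d'espaces rigides de caract\'eristique nulle, conjectur\'e par Bhatt et Hansen. Nous montrons aussi que la cohomologie d'intersection $p$-adique d'un espace rigide propre sur un corps $p$-adique est de de Rham.
\end{abstract}

\maketitle

\section{Introduction}

The decomposition theorem of Beilinson, Bernstein, Deligne and Gabber \cite{BBD} asserts that, for a proper morphism $f\colon X\to Y$ of algebraic varieties, the direct image of the intersection complex of $X$ is a direct sum of shifted intersection complexes of subvarieties of $Y$. Thanks to Gabber's work on \'etale cohomology \cite{ILO}, this statement makes sense over much more general bases, such as the spectrum of a ring of formal power series or of an affinoid algebra. Its proofs rely on Frobenius weights or on Hodge theory, and do not apply to such bases.

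Here we establish the theorem for excellent schemes of equal characteristic. Fix a prime $\ell$. All schemes will be noetherian and separated. We call a scheme $Y$ \emph{admissible} if it is excellent, of finite Krull dimension, defined over a prime field in which $\ell\neq0$, and equipped with a dimension function, that is, a function $\delta\colon Y\to\mathbb Z$ that drops by one under each immediate specialization. A scheme of finite type over $Y$ is admissible in a natural way. If $Z\subset Y$ is closed and irreducible and $L$ is a lisse $\Ql$-sheaf on a dense regular open subset of $Z$, we denote by $\IC_Z(L)$ the associated intersection complex, normalized to be perverse. We write $\IC_Y$ for the sum of the $\IC_Z(\Ql)$ over the irreducible components $Z$ of $Y$.

We say that a perverse sheaf is \emph{split by supports} if it is a finite direct sum of complexes $\IC_Z(L)$. A complex $K$ is \emph{decomposable} if $K\simeq\bigoplus_i\pH^i(K)[-i]$ and each $\pH^i(K)$ is split by supports. A perverse sheaf on $X$ is \emph{geometric} if it is a direct summand of $\pH^a(Rg_*\IC_V)$ for some proper morphism $g\colon V\to X$ and some integer $a$. The basic example is $\IC_X$. We shall prove:

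\begin{Thm}\label{t:main}
Let $Y$ be an admissible scheme, $f\colon X\to Y$ a proper morphism and $P$ a geometric perverse sheaf on $X$. Then $Rf_*P$ is decomposable. If moreover $\eta$ is the first Chern class of an $f$-ample line bundle, then
\begin{equation}\label{e:HL}
\eta^i\colon \pH^{-i}(Rf_*P)\longrightarrow \pH^{i}(Rf_*P)(i)
\end{equation}
is an isomorphism for every $i\geq0$.
\end{Thm}

For schemes of finite type over a field, Theorem~\ref{t:main} follows from \cite{BBD}. Over $\C$, other proofs were given by M.~Saito \cite{Sa88}, whose theory also covers projective morphisms of complex-analytic spaces, and by de Cataldo and Migliorini \cite{CM}. Over a discrete valuation ring, the statement is closely tied to the local invariant cycle theorem and to the weight-monodromy conjecture. In equal characteristic these were treated by Deligne \cite{D80} for families over a curve, and extended to arbitrary discrete valuation rings by Terasoma \cite{Te} and Ito \cite{I}. On the coherent side, Murayama \cite{Mu} extended the relative vanishing theorems to $\Q$-schemes. To our knowledge, Theorem~\ref{t:main} is new already for $X$ regular and $Y=\Spec k[[x_1,\ldots,x_n]]$ with $n$ arbitrary, in any characteristic.

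The lisse sheaves occurring in the decomposition need not be semisimple, as a regular model of the Tate curve over $\C[[t]]$ shows. We make no claim about schemes of mixed characteristic. An affinoid algebra over $\Q_p$, however, contains $\Q$, and so Theorem~\ref{t:main} applies to $p$-adic geometry. Bhatt and Hansen constructed perverse sheaves and intersection complexes on rigid spaces of characteristic zero, and conjectured the decomposition theorem for projective morphisms \cite[\S4]{BH}. We confirm their conjecture.

\begin{Thm}\label{t:rigid}
Let $F$ be a complete nonarchimedean field of characteristic zero and $\ell$ any prime. Let $f\colon X\to Y$ be a projective morphism of quasi-compact quasi-separated rigid spaces over $F$. Then $Rf_*\IC_X$ is a finite direct sum of shifts of intermediate extensions of $\Ql$-local systems on smooth Zariski-locally closed subspaces of $Y$. For $P=\IC_X$ and any $f$-ample line bundle, the maps \eqref{e:HL} are isomorphisms.
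\end{Thm}

Throughout, \emph{projective} means proper and admitting a relatively ample line bundle. Properness alone would not suffice in Theorem~\ref{t:rigid}, because of the elliptic fibration of a Hopf surface. Since $\ell$ may be the residue characteristic, we also obtain the constant coefficient case of another conjecture of \cite[\S4]{BH}.

\begin{Cor}\label{c:dR}
Let $X$ be a proper rigid space over a finite extension $F$ of $\Q_p$. Then the groups $IH^i(X_{\C_p},\Q_p)$ are de Rham representations of the absolute Galois group of $F$.
\end{Cor}

We now describe the proof of Theorem~\ref{t:main}. Its use of Popescu's theorem has a precedent in Mir's approximation theorem for CR mappings \cite{Mi}. The constraint to be preserved in \cite{Mi} is not a system of polynomial equations. Mir adjoins finitely many auxiliary unknowns and relations, chosen so that nearby solutions of the enlarged system satisfy the constraint, and then applies Popescu's theorem \cite{P}.

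In our situation one reduces to $Y=\Spec k[[x]]$. Popescu's theorem exhibits $f$ as the pull-back of a morphism of varieties along a map $\phi\colon Y\to S$ with $S$ smooth, and \cite{BBD} applies over $S$. The difficulty is that $\phi$ need not be flat, so that $\phi^*$ preserves neither perversity nor intersection complexes. We therefore adjoin as unknowns a system of parameters for each stratum of $Y$. By Krull's height theorem, the support conditions then survive the pull-back. When $X$ is regular, Poincar\'e duality shows that $\phi^*$ commutes with duality on the whole direct image, hence on each of its summands, and the cosupport conditions follow. To reach singular $X$ we need regular alterations over $k[[x]]$. We obtain them by making the data algebraic in one variable at a time.

Several ingredients come from elsewhere. The reduction to varieties by smoothing is the method of \cite{Te,I} in dimension one. Keeping track of heights during an approximation goes back to Peskine and Szpiro \cite{PS}. The commutation of $\phi^*$ with duality is a form of T.~Saito's transversality condition \cite{Sa17}. The algebraization in one variable is Gabber's \cite[Exp.~V]{ILO}, and its consequence for alterations, Proposition~\ref{p:alter}, may well be known to experts.

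Section~\ref{s:prelim} collects the results that we quote and some formal lemmas. Regular alterations are constructed in Section~\ref{s:alter}. The approximation argument occupies Section~\ref{s:model}, and the three statements above are deduced in Section~\ref{s:final}.

\section{Preliminaries}\label{s:prelim}

\subsection{Two approximation theorems}
Recall that a morphism is \emph{regular} if it is flat with geometrically regular fibres. If $Y$ is excellent and $y\in Y$, then $\Spec\widehat{\mathcal O}_{Y,y}\to Y$ is regular.

\begin{Thm}[Popescu \cite{P}]\label{t:popescu}
A regular noetherian ring containing a prime field $k_0$ is a filtered colimit of smooth $k_0$-algebras.
\end{Thm}

In other words, every solution in such a ring of a polynomial system over $k_0$ belongs to a family of solutions parametrized by a smooth variety. We use this together with the limit theorems of \cite[\S8]{EGA}.

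\begin{Thm}[{Elkik \cite[Th\'eor\`eme 5]{E}}]\label{t:elkik}
Let $H$ be a noetherian ring, henselian along an ideal $(g)$, and let $\widehat H$ be its $g$-adic completion. Every finite \'etale $\widehat H[1/g]$-algebra is the base change of a finite \'etale $H[1/g]$-algebra.
\end{Thm}

\subsection{Perverse sheaves on admissible schemes}
Let $Y$ be admissible. We write $D(Y)=D^b_c(Y,\Ql)$ and $\codim y=\dim\mathcal O_{Y,y}$. For an irreducible closed subset $Z$, we let $\delta(Z)$ be the value of $\delta$ at its generic point. Stalks are taken at geometric points. If $f\colon X\to Y$ is of finite type, $X$ is given the dimension function
$$x\longmapsto\delta(f(x))+\operatorname{trdeg}\big(\kappa(x)/\kappa(f(x))\big).$$
The following facts are due to Gabber. For the passage from finite to $\ell$-adic coefficients, see \cite[\S\S6.7--6.8]{BS}.

\smallskip
(P1) \cite[Exp.~XIII, XVII]{ILO} The categories $D(\cdot)$ are stable under the six operations for morphisms of finite type. The function $\delta$ determines a dualizing complex, compatible with $f^!$, and hence a duality $\DD$ on $D(Y)$. If $Y$ is regular and $\delta=e-\codim$, the dualizing complex is $\Ql(e)[2e]$.

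\smallskip
(P2) \cite[Exp.~XVI, \S\S2--3]{ILO} If $\iota$ is a closed immersion of regular schemes of pure codimension $r$, its cycle class is an isomorphism $\Ql(-r)[-2r]\to\iota^!\Ql$. The cycle class is compatible with any base change after which $\iota$ is still a regular immersion of codimension $r$.

\smallskip
(P3) \cite{G}, \cite[\S2.2]{BBD} Let $\pD^{\leq0}$ consist of the $K$ such that $\HH^j(K)_y=0$ for $j>-\delta(y)$, and let $\pD^{\geq0}=\DD(\pD^{\leq0})$. This is a bounded $t$-structure, with the usual formalism of gluing and intermediate extension.

\smallskip
(P4) \cite[Exp.~XVII, \S4]{ILO} Let $u\colon Y'\to Y$ be a regular morphism, with $Y'$ excellent of finite dimension. Give $Y'$ the dimension function $\delta(u(y'))-\dim\mathcal O_{u^{-1}(u(y')),y'}$. Then $u^*$ commutes with the six operations and with $\DD$.

\smallskip
In (P4), the functor $u^*$ visibly preserves $\pD^{\leq0}$. It is therefore $t$-exact by duality. Adding a constant to $\delta$ only shifts the perverse $t$-structures, and has no effect on Theorem~\ref{t:main}.

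\subsection{Decomposable complexes}
We shall use two descriptions of the perverse sheaves that are split by supports. The first is suited to pull-back, and the second to descent.

\begin{Def}\label{d:type}
Let $c\in\mathbb Z$. A complex $K\in D(Y)$ has \emph{type $c$} if, for both $G=K$ and $G=\DD K$, and for all $j$ and $y$,
\begin{equation}\label{e:type}
\HH^j(G)_y\neq0\quad\Longrightarrow\quad j<-\delta(y)\ \text{ or }\ j=-\delta(y)=c.
\end{equation}
\end{Def}

\begin{Lem}\label{l:type}
A complex has type $c$ if and only if it is a finite direct sum of complexes $\IC_Z(L)$ with $\delta(Z)=-c$.
\end{Lem}

\begin{proof}
For $\IC_Z(L)$, the conditions \eqref{e:type} are the usual strict support and cosupport conditions. Conversely, let $K$ have type $c$. Then $K$ is perverse. Choose a dense regular open subset $U$ of its support on which its cohomology sheaves are lisse. On the component of $U$ with generic point $y$, the perverse sheaf $K$ is concentrated in degree $-\delta(y)$, so that $-\delta(y)=c$. Let $i$ be the inclusion of the complement of $U$ in the support. On this complement we have $-\delta>c$, so $i^*K$ and $i^*\DD K$ lie in $\pD^{\leq-1}$. Thus $K$ is the intermediate extension of $K|_U$.
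\end{proof}

The next lemma is a version of the splitting criteria of \cite{Sa88,CM}.

\begin{Lem}\label{l:criterion}
A perverse sheaf $P$ on $Y$ is split by supports if and only if, for every closed immersion $i\colon Z\to Y$, the natural map
\begin{equation}\label{e:criterion}
\pH^0(i^!P)\longrightarrow\pH^0(i^*P)
\end{equation}
is an isomorphism.
\end{Lem}

\begin{proof}
The two sides of \eqref{e:criterion} are the largest subobject and the largest quotient of $P$ supported on $Z$. For $P=\IC_T(L)$, both equal $P$ if $T\subset Z$, and both vanish otherwise.

For the converse, choose a dense regular open subset $U$ of the support of $P$ on which the cohomology sheaves of $P$ are lisse. Let $Z$ be its complement in the support. Since \eqref{e:criterion} is an isomorphism, we have $P=P'\oplus P''$, where $P''$ is supported on $Z$ and $P'$ has no nonzero subobject or quotient supported on $Z$. Hence $P'$ is the intermediate extension of $P|_U$. The summand $P''$ inherits the hypothesis, and we conclude by induction on the dimension of the support.
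\end{proof}

\begin{Lem}\label{l:formal}
Let $Y$ be admissible and $K\in D(Y)$.
\begin{enumerate}
\item[(a)] If $\eta\colon K\to K(1)[2]$ induces isomorphisms $\eta^i\colon\pH^{-i}(K)\to\pH^i(K)(i)$ for all $i\geq0$, then $K\simeq\bigoplus_i\pH^i(K)[-i]$.
\item[(b)] A direct summand of a decomposable complex is decomposable.
\item[(c)] Let $u_\alpha\colon Y_\alpha\to Y$ be regular morphisms as in {\rm(P4)} whose images cover $Y$. A perverse sheaf on $Y$ is split by supports as soon as all its pull-backs are. A morphism in $D(Y)$ is an isomorphism as soon as all its pull-backs are.
\item[(d)] For $u\colon Y'\to Y$ as in {\rm(P4)}, we have $u^*\IC_Y=\IC_{Y'}$, and $u^*$ preserves geometric perverse sheaves.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) is Deligne's theorem \cite{D94}, which holds for any bounded $t$-structure.

For (b), let $K'$ be a summand of a decomposable complex $K$. Choose maps $\pH^i(K)[-i]\to K$ inducing the identity on $\pH^i$. The composites
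$$\pH^i(K')[-i]\to\pH^i(K)[-i]\to K\to K'$$
add up to an isomorphism. Each $\pH^i(K')$ is split by supports, because the criterion of Lemma~\ref{l:criterion} passes to summands.

The second assertion of (c) is checked on stalks. The first follows by applying it to \eqref{e:criterion}, whose formation commutes with $u_\alpha^*$.

For (d), note that $u^*$ preserves complexes of type $c$, since it commutes with $\DD$ and $\delta(y')\leq\delta(u(y'))$. Applying Lemma~\ref{l:type} to each irreducible component of $Y$ gives $u^*\IC_Y=\IC_{Y'}$. The same holds for any scheme proper over $Y$, and the last assertion follows by proper base change.
\end{proof}

We shall use the classical decomposition theorem in the following form.

\begin{Thm}[\cite{BBD}]\label{t:BBD}
Let $S$ be of finite type over a prime field $k_0$ in which $\ell\neq0$, and let $\pi\colon\PP^N_S\to S$ be the projection. Let $W$ be smooth over $k_0$ and let $g\colon W\to\PP^N_S$ be projective. Then $Rg_*\Ql$ is decomposable. For every $Q=\pH^a(Rg_*\Ql)$, the complex $R\pi_*Q$ is decomposable, and the maps \eqref{e:HL} for $\pi$, $Q$ and $\mathcal O(1)$ are isomorphisms.
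\end{Thm}

Indeed, over $\overline{\F}_p$ or $\C$, and after extension of coefficients, all the perverse cohomology sheaves in question are semisimple, and relative hard Lefschetz holds for both $g$ and $\pi$ \cite[5.3.8, 5.4.4, 5.4.10, 6.2.5, 6.2.10]{BBD}. Extension of coefficients does not affect the invertibility of \eqref{e:HL} or \eqref{e:criterion}. Parts (c) and (a) of Lemma~\ref{l:formal} then give the statement over $k_0$.

\section{An algebraicity property for alterations of complete local rings}\label{s:alter}

An \emph{alteration} is a proper, surjective, generically finite morphism of integral schemes. In this section we show that regular alterations exist over any complete local ring containing a field. In characteristic zero, resolution of singularities \cite{T12} can be used instead.

\subsection{Statement of the property}
After a blow-up, an alteration of a complete local domain of dimension $n$ comes from a scheme of finite type over a complete local ring of dimension $n-1$. The precise statement is as follows.

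\begin{Pro}\label{p:partial}
Let $A$ be a complete local domain of dimension $n\geq1$ containing a field, $X\to\Spec A$ an alteration and $Z\subsetneq X$ a closed subset. Then there exist a field $\kappa$, an integral scheme $X_0$ of finite type over $\kappa[[x_1,\ldots,x_{n-1}]]$, a nonzero function $g$ on $X_0$, an integral scheme $X_1$, and morphisms
$$X\xleftarrow{\ b\ }X_1\xrightarrow{\ u\ }X_0$$
such that $b$ is projective and birational, $u$ is regular, and $b^{-1}(Z)$ is the support of an effective Cartier divisor and is contained in $\{u^*g=0\}$.
\end{Pro}

\subsection{Proof of Proposition~\ref{p:partial}}
Let $B$ be the integral closure of $A$ in the function field of $X$. It is a complete normal local domain, finite over $A$. The normalized blow-up of $X$ along $Z$ is proper and birational over $\Spec B$. By \cite[5.7.12]{RG}, it is dominated by the blow-up $X_1$ of a nonzero ideal $I\subset B$. The resulting morphism $b\colon X_1\to X$ is birational, and it is projective because $X_1$ is projective over $A$. By construction, $b^{-1}(Z)$ is the support of an effective Cartier divisor.

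There is a subring $R=\kappa[[x_1,\ldots,x_n]]$ of $B$ over which $B$ is finite and generically \'etale. This is Cohen's structure theorem in characteristic zero, and the Cohen--Gabber theorem \cite[Exp.~IV, 2.1.1]{ILO} in positive characteristic. The image of $b^{-1}(Z)$ in $\Spec R$ is a proper closed subset, and $I\cap R\neq0$. We can therefore choose a nonzero nonunit $g\in I\cap R$ that vanishes on $b^{-1}(Z)$ and is such that $B[1/g]$ is \'etale over $R[1/g]$. After a change of variables $x_i\mapsto x_i+x_n^{e_i}$, $i<n$, and multiplication by a unit, $g$ is a Weierstrass polynomial in $x_n$ over $R'=\kappa[[x_1,\ldots,x_{n-1}]]$.

Let $H$ be the henselization of $R'[x_n]$ at the origin. It is an excellent regular local ring with completion $R$, so $H\to R$ is regular. For each $m\geq1$, the ring $R'[x_n]/(g^m)$ is local and finite over $R'$, hence complete. It follows that
\begin{equation}\label{e:quot}
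R'[x_n]/(g^m)=H/(g^m)=R/(g^m),
\end{equation}
and so $R$ is the $g$-adic completion of $H$.

By Theorem~\ref{t:elkik}, $B[1/g]$ comes from a finite \'etale $H[1/g]$-algebra. Let $B_0$ be the integral closure of $H$ in this algebra; it is finite over $H$. The ring $B_0\otimes_HR$ is normal because $H\to R$ is regular. It is also finite and torsion-free over $R$, and it agrees with $B$ after inverting $g$. Therefore $B_0\otimes_HR=B$. By \eqref{e:quot} we have $B_0/(g)=B/(g)$, and since $g\in I$, we get $I=I_0B$ for an ideal $I_0\subset B_0$. As blowing up commutes with flat base change, $X_1$ is the base change to $R$ of a projective $H$-scheme.

Now $H$ is a filtered colimit of \'etale $R'[x_n]$-algebras. For one such algebra $E$, we have $X_1=X_E\times_{\Spec E}\Spec R$ with $X_E$ projective over $E$. Let $X_0\subset X_E$ be the closure of the image of $X_1$, with its reduced structure. It is integral. Its base change to $R$ is a closed subscheme of $X_1$ through which the identity of $X_1$ factors, so this base change is $X_1$. Since $E\to R$ is regular, so is the projection $u\colon X_1\to X_0$. Finally, $g\in R'[x_n]$ defines a function on $X_0$, which is nonzero because $u^*g\neq0$. \qed

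\subsection{An application to regular alterations}
Call an integral scheme $X$ \emph{resolvable} if, for each closed subset $Z\subsetneq X$, there is a projective alteration $h\colon W\to X$ such that $W$ is regular and $h^{-1}(Z)$ is the support of a strict normal crossings divisor. We need the following relative form of de Jong's theorem \cite[\S5]{J}. It is contained in \cite[Theorem 4.3.1]{T17}, applied with the set of all primes.

\begin{Thm}\label{t:dejong}
Let $S$ be an integral excellent scheme of finite dimension, all of whose alterations are resolvable. Then every integral scheme of finite type and dominant over $S$ is resolvable.
\end{Thm}

\begin{Pro}\label{p:alter}
Every integral scheme $X$ of finite type over a complete noetherian local ring $A$ containing a field is resolvable.
\end{Pro}

\begin{proof}
We argue by induction on $n=\dim A$. Replacing $A$ by a quotient, we may suppose that $A$ is a domain and that $X$ dominates $\Spec A$. By Theorem~\ref{t:dejong}, it suffices to treat the case where $X$ is an alteration of $\Spec A$. If $n=0$, then $X$ is the spectrum of a field and there is nothing to prove.

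Let $n\geq1$, let $Z\subsetneq X$ be closed, and apply Proposition~\ref{p:partial}. By induction, there is a projective alteration $W_0\to X_0$ with $W_0$ regular, on which $\{g=0\}$ is the support of a strict normal crossings divisor. Since $u$ is regular, $W_0\times_{X_0}X_1$ has the same two properties. It is projective and surjective over $X_1$. Its generic fibre over $X_1$ is finite, because the flat morphism $u$ maps generic point to generic point.

Let $W$ be a connected component of $W_0\times_{X_0}X_1$ that dominates $X_1$. Then $W\to X$ is a projective alteration. The inverse image of $Z$ in $W$ is the support of a Cartier divisor and lies in $\{g=0\}$. It is thus a union of components of a strict normal crossings divisor.
\end{proof}

\section{A smooth algebraic family associated to a given projective morphism}\label{s:model}

In this section we prove the decomposition theorem over $k[[x_1,\ldots,x_n]]$ for sheaves coming from a regular scheme. We first give conditions under which a decomposition survives a pull-back that need not be flat. We then show that these conditions can be imposed in Theorem~\ref{t:popescu}.

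\subsection{Complexes adapted to a morphism}
Let $\phi\colon Y\to S$ be a morphism of regular admissible schemes, not necessarily of finite type. We give both schemes the dimension function $e-\codim$, with the same integer $e$. Writing $K^\vee=R\mathcal{H}om(K,\Ql)$, we then have $\DD K=K^\vee(e)[2e]$ on both.

\begin{Def}\label{d:adapted}
A finite partition of $S$ into locally closed subsets $S_a$ is \emph{$\phi$-proper} if there are integers $c_a$ such that
$$\codim s\leq c_a\leq\codim y$$
for every generic point $s$ of $S_a$ and every $y\in\phi^{-1}(S_a)$. A complex $K\in D(S)$ is \emph{adapted} to $\phi$ if
\begin{enumerate}
\item[(i)] the natural map $\phi^*(K^\vee)\to(\phi^*K)^\vee$ is an isomorphism;
\item[(ii)] the cohomology sheaves of $K$ and $K^\vee$ are lisse on the members of some $\phi$-proper partition.
\end{enumerate}
\end{Def}

Both conditions pass to shifts, twists and direct summands.

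\begin{Lem}\label{l:pullback}
Let $K\in D(S)$ be decomposable and adapted to $\phi$. Then $\phi^*K$ is decomposable. Moreover, there are isomorphisms $\pH^i(\phi^*K)\simeq\phi^*\pH^i(K)$, functorial for morphisms between such complexes.
\end{Lem}

\begin{proof}
Write $K$ as a sum of shifts of perverse sheaves $P=\IC_Z(L)$. Each such $P$ is adapted, and has some type $c$. We claim that $\phi^*P$ has type $c$.

By (i) we have $\DD\phi^*P\simeq\phi^*\DD P$. It is thus enough to check \eqref{e:type} for $\phi^*G$, where $G$ is $P$ or $\DD P$. Suppose that $\HH^j(G)_{\phi(y)}\neq0$. Let $S_a$ be the member of the partition containing $\phi(y)$, and let $s$ be the generic point of an irreducible component of $S_a$ through $\phi(y)$. Since $\HH^j(G)$ is lisse on $S_a$, its stalk at $s$ is nonzero. Hence either $j<-\delta(s)$ or $j=-\delta(s)=c$. As the partition is $\phi$-proper, we have $-\delta(s)\leq-\delta(y)$. Therefore either $j<-\delta(y)$ or $j=-\delta(y)=c$, which proves the claim.

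By Lemma~\ref{l:type}, each $\phi^*\pH^i(K)$ is perverse and split by supports, so $\phi^*K$ is decomposable. It also follows that $\phi^*\,{}^p\tau_{\leq i}K\in\pD^{\leq i}$ and $\phi^*\,{}^p\tau_{>i}K\in\pD^{>i}$ for all $i$. Thus $\phi^*$ takes the truncation triangles of $K$ to those of $\phi^*K$. The uniqueness of these triangles gives the last assertion.
\end{proof}

Condition (i) will come from Poincar\'e duality. A subscript $Y$ denotes base change along $\phi$.

\begin{Lem}\label{l:duality}
Let $W\subset\PP^N_S\times_S\PP^M_S$ be a regular closed subscheme of pure codimension $r$. Suppose that $W_Y$ is regular of pure codimension $r$ in $\PP^N_Y\times_Y\PP^M_Y$. Let $T$ be either $\PP^N_S$ or $S$, let $q\colon W\to T$ be the projection, and put $K=Rq_*\Ql$. Then $K$ satisfies condition {\rm(i)} for $T_Y\to T$, and $K^\vee$ is isomorphic to a shift of a twist of $K$.
\end{Lem}

\begin{proof}
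We write $\phi$ for all base changes of $\phi$. Let $\iota$ be the inclusion of $W$. Then $(\iota_*\Ql)^\vee=\iota_*\iota^!\Ql$, and the map in (i) for $\iota_*\Ql$ is the direct image of the base change map $\phi^*\iota^!\Ql\to\iota_Y^!\Ql$. By (P2), the cycle classes identify the latter with the identity of $\Ql(-r)[-2r]$. Both assertions therefore hold for $\iota_*\Ql$.

It remains to see that they are preserved by direct image along the projection $p$ of a relative projective space, say of dimension $m$. For any constructible complex $G$, cup product and trace give a pairing
\begin{equation}\label{e:pairing}
Rp_*G\otimes Rp_*(G^\vee)(m)[2m]\longrightarrow Rp_*\Ql(m)[2m]\longrightarrow\Ql .
\end{equation}
By Poincar\'e duality, it identifies $Rp_*(G^\vee)(m)[2m]$ with $(Rp_*G)^\vee$. This takes care of the second assertion.

The functor $Rp_*$, the cup product and the trace all commute with arbitrary base change. If $G$ satisfies (i), the pull-back of \eqref{e:pairing} by $\phi$ is therefore the pairing \eqref{e:pairing} for $p_Y$ and $\phi^*G$. By Poincar\'e duality for $p_Y$, it identifies $\phi^*((Rp_*G)^\vee)$ with $(\phi^*Rp_*G)^\vee$. This is condition (i) for $Rp_*G$.
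\end{proof}

\subsection{Construction of the family}
Condition (ii) is an inequality between codimensions. The next lemma enforces it through finitely many additional unknowns and relations.

\begin{Lem}\label{l:partition}
Let a noetherian scheme $Y$ be the limit of a cofiltered system of noetherian schemes $S_\lambda$, $\lambda\geq0$, with affine transition maps. Denote the projections by $\phi_\lambda\colon Y\to S_\lambda$. Let $\Sigma$ be a finite partition of $S_0$ into locally closed subsets. Then, for all large $\lambda$, the inverse image of $\Sigma$ in $S_\lambda$ has a $\phi_\lambda$-proper refinement.
\end{Lem}

\begin{proof}
Let $T\subset Y$ be closed and nonempty, let $y$ be a generic point of $T$, and put $c=\codim y$. Choose an affine neighbourhood $U$ of $y$ in $Y$ and functions $t_1,\ldots,t_c$ on $U$ forming a system of parameters of $\mathcal O_{Y,y}$. After shrinking $U$, we have
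$$T\cap U=\overline{\{y\}}\cap U=\{t_1=\cdots=t_c=0\},$$
and $\phi_0$ maps this set into a single member of $\Sigma$. All of its points have codimension at least $c$.

Start with $T=Y$ and repeat the construction with $T\setminus U$. Since $Y$ is noetherian, we obtain a finite partition of $Y$ into sets
$$Y_a=\{t_{a,1}=\cdots=t_{a,c_a}=0\}\subset U_a .$$
Each $Y_a$ maps into one member $\Sigma_a$ of $\Sigma$, and consists of points of codimension at least $c_a$.

For some index, the $U_a$ descend to open subsets and the $t_{a,j}$ to functions on them. For all larger $\lambda$, their zero sets are locally closed subsets $S_{\lambda,a}\subset S_\lambda$, compatible with the transition maps, such that $\phi_\lambda^{-1}(S_{\lambda,a})=Y_a$. We want these sets to be pairwise disjoint, to cover $S_\lambda$, and to map into the $\Sigma_a$. These requirements say that finitely many constructible sets are empty. The inverse images of those sets in $Y$ are empty, so the requirements hold for all large $\lambda$ \cite[8.3.4]{EGA}. Finally, by Krull's height theorem, every generic point of $S_{\lambda,a}$ has codimension at most $c_a$.
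\end{proof}

We can now carry out the approximation.

\begin{Pro}\label{p:core}
Let $Y=\Spec k[[x_1,\ldots,x_n]]$, where $k$ is a field in which $\ell\neq0$, and let $\pi\colon\PP^N_Y\to Y$ be the projection. Let $W$ be regular, let $g\colon W\to\PP^N_Y$ be projective, and let $Q=\pH^a(Rg_*\Ql)$. Then $R\pi_*Q$ is decomposable, and the maps \eqref{e:HL} for $\pi$, $Q$ and $\mathcal O(1)$ are isomorphisms.
\end{Pro}

\begin{proof}
We may suppose that $W$ is connected and that $\delta=-\codim$ on $Y$. Embed $W$ in some $\PP^N_Y\times_Y\PP^M_Y$ so that $g$ is the first projection, and let $r$ be its codimension. The ideal of $W$ is locally generated by $r$ elements.

By Theorem~\ref{t:popescu}, $Y=\varprojlim S_\lambda$ with $S_\lambda$ affine and smooth over the prime field $k_0$. For some index, which we call $0$, the scheme $W$ descends to a closed subscheme $W_0\subset\PP^N_{S_0}\times_{S_0}\PP^M_{S_0}$ whose ideal is again locally generated by $r$ elements. Choose finite partitions of $\PP^N_{S_0}$ and of $S_0$ into locally closed subsets on which all higher direct images of the constant sheaf of $W_0$ are lisse.

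Apply Lemma~\ref{l:partition} to $Y=\varprojlim S_\lambda$ and to $\PP^N_Y=\varprojlim\PP^N_{S_\lambda}$, and fix a $\lambda$ that works for both. Put $S=S_\lambda$ and $W_S=W_0\times_{S_0}S$. Denote the natural maps by
$$\phi\colon Y\to S,\qquad\psi\colon\PP^N_Y\to\PP^N_S,\qquad W_S\xrightarrow{\ g_S\ }\PP^N_S\xrightarrow{\ \pi_S\ }S,$$
and set $K=Rg_{S*}\Ql$. By proper base change, the cohomology sheaves of $K$ are lisse on a $\psi$-proper partition, and those of $R\pi_{S*}K$ on a $\phi$-proper partition. This remains true if $S$ is replaced by an open subset containing $\phi(Y)$.

We claim that, after such a replacement, $W_S$ is regular of pure codimension $r$. Any point $w'\in W_S$ lying over $\phi(Y)$ is the image of a point $w\in W$. Take $r$ generators of the ideal of $W_S$ at $w'$. Their pull-backs generate the ideal of the regular subscheme $W$ at $w$, so they are linearly independent in $\mathfrak m_w/\mathfrak m_w^2$, where the maximal ideal is that of the ambient scheme. The generators are then linearly independent in $\mathfrak m_{w'}/\mathfrak m_{w'}^2$, and $W_S$ is regular of codimension $r$ at $w'$. The points of $W_S$ where this fails form a closed subset. Its image in $S$ is closed and does not meet $\phi(Y)$, and removing this image proves the claim.

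Give $S$ the dimension function $-\codim$. On both $\PP^N_S$ and $\PP^N_Y$, the induced dimension function is $N-\codim$. By Lemma~\ref{l:duality}, $K$ is adapted to $\psi$ and $R\pi_{S*}K$ is adapted to $\phi$. Since $k_0$ is perfect, $W_S$ is smooth over $k_0$, and Theorem~\ref{t:BBD} applies.

In particular, $K$ is decomposable. Put $Q_S=\pH^a(K)$. Since $\psi^*K=Rg_*\Ql$, Lemma~\ref{l:pullback} gives $Q\simeq\psi^*Q_S$. Hence
$$R\pi_*Q\simeq\phi^*R\pi_{S*}Q_S,$$
compatibly with the action of $c_1(\mathcal O(1))$. The complex $R\pi_{S*}Q_S$ is decomposable by Theorem~\ref{t:BBD}. It is adapted to $\phi$, being a direct summand of $R\pi_{S*}K[a]$. By Lemma~\ref{l:pullback} again, $R\pi_*Q$ is decomposable, and its Lefschetz maps \eqref{e:HL} are the pull-backs of those of $R\pi_{S*}Q_S$. The latter are isomorphisms by Theorem~\ref{t:BBD}.
\end{proof}

\section{Proofs of Theorems~\ref{t:main} and \ref{t:rigid}}\label{s:final}

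We begin with a standard observation.

\begin{Lem}\label{l:summand}
Let $h\colon W\to V$ be an alteration of an admissible scheme $V$. If $Rh_*\IC_W$ is decomposable, it has $\IC_V$ as a direct summand.
\end{Lem}

\begin{proof}
Choose a dense regular open subset $U\subset V$ over which $W$ is regular and $h$ is the composite of a finite universal homeomorphism and a finite \'etale map. On $U$ we have $Rh_*\IC_W=L[\delta(V)]$ with $L$ lisse, and the trace exhibits $\Ql$ as a summand of $L$. After shrinking $U$, the terms with support $V$ in the decomposition of $Rh_*\IC_W$ add up to $\IC_V(L)$, which has $\IC_V$ as a summand.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t:main}}]
Suppose first that $f$ is projective, and fix an $f$-ample line bundle. By Lemma~\ref{l:formal}(a), it suffices to show that the maps \eqref{e:HL} are isomorphisms and that the $\pH^i(Rf_*P)$ are split by supports. By Lemma~\ref{l:formal}(c), both properties can be checked after the regular base changes $\Spec\widehat{\mathcal O}_{Y,y}\to Y$. By Lemma~\ref{l:formal}(d), these base changes preserve $\IC_X$ and geometric perverse sheaves. They also preserve the regularity of $X$, when it holds.

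By Cohen's theorem, $\widehat{\mathcal O}_{Y,y}$ is a quotient of some $k[[x_1,\ldots,x_n]]$. Its dimension function extends, being unique up to a constant, and direct image under a closed immersion does not affect the two properties. Replacing the line bundle by a power multiplies $\eta$ by a nonzero integer. For projective $f$, we may therefore assume that
\begin{equation}\label{e:local}
Y=\Spec k[[x_1,\ldots,x_n]],\qquad X\subset\PP^N_Y,\qquad\eta=c_1(\mathcal O(1)).
\end{equation}

{\sc First case:} $f$ is projective, $X$ is regular and $P=\IC_X$. Assume \eqref{e:local}. On each connected component of $X$, the sheaf $P$ is a shift of $\Ql$. Proposition~\ref{p:core}, applied to the inclusions of these components in $\PP^N_Y$, gives the conclusion. This case is thus settled over every admissible base.

{\sc Second case:} $f$ is projective and $P$ is geometric. Assume \eqref{e:local} again. Both conclusions pass to finite sums and to summands, so we may suppose that $P=\pH^a(Rg_*\IC_V)$ with $g\colon V\to X$ proper and $V$ integral. By Chow's lemma and Proposition~\ref{p:alter}, there is an alteration $h\colon W\to V$ with $W$ regular and projective over $Y$. In particular, $h$ and $gh$ are projective.

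By the first case, applied over the base $V$, the complex $Rh_*\IC_W$ is decomposable. By Lemma~\ref{l:summand}, it has $\IC_V$ as a summand. Hence $P$ is a summand of
$$\pH^a(R(gh)_*\IC_W)=\pH^{a+\delta(W)}(R(gh)_*\Ql).$$
The conclusion follows from Proposition~\ref{p:core}, applied to $gh\colon W\to\PP^N_Y$. This proves the theorem for all projective morphisms of admissible schemes.

{\sc Third case:} $f$ is proper. Only decomposability remains to be shown. As before, let $P=\pH^a(Rg_*\IC_V)$ with $V$ integral. By Chow's lemma, there is a proper birational morphism $h\colon V'\to V$ with $V'$ integral and projective over $Y$. The morphisms $h$, $gh$ and $fgh$ are projective, so the three corresponding direct images of $\IC_{V'}$ are decomposable. From the first and Lemma~\ref{l:summand}, $P$ is a summand of $\pH^a(R(gh)_*\IC_{V'})$. From the second, $P[-a]$ is a summand of $R(gh)_*\IC_{V'}$. Therefore $Rf_*P[-a]$ is a summand of the third, and Lemma~\ref{l:formal}(b) completes the proof.
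\end{proof}

For rigid spaces over $F$, we use the following results of \cite[\S\S3--4]{BH}, which hold for every prime $\ell$.

\smallskip
(R1) On quasi-compact quasi-separated rigid spaces, the categories $D^b_{zc}(\cdot,\Ql)$ of Zariski-constructible complexes carry a Verdier duality, proper direct images, and functors $i^*$, $i^!$ for Zariski-closed immersions. The conditions $\dim\operatorname{supp}\HH^j\leq-j$ and their duals define a bounded perverse $t$-structure, and intermediate extensions have their usual characterization. All of this is compatible with restriction to quasi-compact open subspaces and with extension of $F$.

\smallskip
(R2) Let $A$ be an affinoid $F$-algebra, and give projective $A$-schemes the dimension function $x\mapsto\dim\overline{\{x\}}$. On such schemes, analytification of constructible complexes commutes with inverse images, proper direct images and duality.

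\smallskip
Analytification preserves dimensions of supports. By (R2), it is therefore $t$-exact, commutes with $i^!$, and takes intersection complexes to intersection complexes.

\begin{proof}[Proof of Theorem~{\rm\ref{t:rigid}}]
Fix an $f$-ample line bundle. Cover $Y$ by finitely many affinoids $\Sp A$, over each of which a power of this bundle embeds $X$ in a projective space. By relative GAGA, the restriction of $f$ over $\Sp A$ is the analytification of a projective morphism $\mathcal X\to\Spec A$. The ring $A$ is excellent, has finite dimension and contains $\Q$. Thus $\Spec A$ is admissible, and Theorem~\ref{t:main} applies to $\IC_{\mathcal X}$.

It follows that the maps \eqref{e:HL} for $f$ and $\IC_X$ are isomorphisms over each $\Sp A$, and hence over $Y$. Deligne's theorem \cite{D94} now gives
$$Rf_*\IC_X\simeq\bigoplus_jP_j[-j],\qquad P_j=\pH^j(Rf_*\IC_X).$$

Let $i\colon Z\to Y$ be a Zariski-closed immersion. Over $\Sp A$, it is defined by an ideal of $A$. The map \eqref{e:criterion} for $P_j$ restricts there to the analytification of the corresponding map on $\Spec A$, which is an isomorphism by Theorem~\ref{t:main} and Lemma~\ref{l:criterion}. So \eqref{e:criterion} is an isomorphism on $Y$, for every $Z$.

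We conclude as in Lemma~\ref{l:criterion}. Take for $Z$ the complement, in the support of $P_j$, of a dense smooth Zariski-open subset $U$ on which the cohomology sheaves of $P_j$ are lisse. Then $P_j$ is the direct sum of the intermediate extension of $P_j|_U$ and of a perverse sheaf supported on $Z$. The latter satisfies the same criterion, and induction on the dimension of the support finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{c:dR}}]
We may suppose that $X$ is reduced and irreducible, of dimension $d$. By \cite[\S5.2]{T12}, there is a finite composite of blow-ups $h\colon W\to X$ such that $W$ is smooth and $h$ is an isomorphism over the smooth locus of $X$. The morphism $h$ is projective. By Theorem~\ref{t:rigid} with $\ell=p$, the complex $Rh_*\Q_p[d]$ is a sum of shifted intermediate extensions. Restricting to the smooth locus shows that the part with support $X$ is $\IC_X$.

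This splitting is defined over $F$. Consequently, the intersection cohomology of $X_{\C_p}$ is a Galois-equivariant direct summand of the $\Q_p$-cohomology of $W_{\C_p}$. Since $W$ is smooth and proper over $F$, the latter is de Rham by Scholze's theorem \cite[Corollary 1.8]{Sc}, and so are its direct summands.
\end{proof}

\end{document}
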